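\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathscr E}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\ff}{\mathbf f}
\newcommand{\GG}{\mathbf G}
\newcommand{\HH}{\mathbf H}
\newcommand{\rr}{\mathbf r}
\newcommand{\uu}{\mathsf u}
\newcommand{\la}{\lessapprox}
\newcommand{\ov}{\overline}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\SL}{\operatorname{SL}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

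\begin{document}
\title[Metaplectic cusp forms over primes]{Metaplectic cusp forms over primes:\\ beyond the exponent $5/6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the smoothed sum of the Fourier coefficients of a cubic metaplectic cusp form over primes of norm about $X$ is $O(X^{5/6-\delta})$, for an absolute constant $\delta>0$. The previous exponent, due to Dunn, was $33/34$. Since $X^{5/6}$ is the order of Patterson's bias for the cubic theta function, the result shows that cusp forms have no such bias. For a sharp cutoff we replace the exponent $577/578$ by $11/13$.

The proof combines an exact functional equation for a family of Rankin--Selberg convolutions with two different amplifications by Hecke operators.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and statement of results}
Fourier coefficients of metaplectic forms are not multiplicative, and one can hope for a power saving in their sums over primes without locating the zeros of an $L$-function. Duke and Iwaniec \cite{DI} obtained such a saving in half-integral weight. On the cubic cover the best understood form is Patterson's theta function \cite{P1}, whose coefficients at primes are cubic Gauss sums. Heath-Brown \cite{HB2} bounded their sum by $X^{5/6+\varepsilon}$. Patterson predicted a main term of order $X^{5/6}$ when primes carry logarithmic weights. This was confirmed under GRH by Dunn and Radziwi{\l\l} \cite{DR}, and the recent preprint \cite{O1} removes the hypothesis. These works use the twisted multiplicativity of Gauss sums to pass to character sums, where strong large sieve inequalities are available \cite{HB2,dF,dFDH}. Cusp forms have no such property, and the best result known to us for them is that of Dunn \cite{Du}.

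Let $\omega=e^{2\pi i/3}$, $\OO=\mathbb Z[\omega]$, $\lambda=\sqrt{-3}$, $N(z)=|z|^2$ and $\check e(z)=e^{2\pi i(z+\ov z)}$. Call $m\in\OO$ \emph{primary} if $m\equiv1\pmod 3$, and then put $\chi_m=(\frac{\cdot}{m})_3$. Let $\Gamma=\SL_2(\OO)$, with principal congruence subgroups $\Gamma(C)$. The Kubota character $\kappa\mat abcd=(\frac ca)_3$ of $\Gamma(3)$ extends to $\Gamma_2=\SL_2(\mathbb Z)\Gamma(3)$, trivially on $\SL_2(\mathbb Z)$. We fix a Maass cusp form $f$ on $\Gamma_2\backslash\mathbb H^3$ with character $\kappa$, and write
\[
f(z,y)=\sum_{0\ne\nu\in\lambda^{-3}\OO}\rho_f(\nu)\,yK_{\tau_f-1}(4\pi|\nu|y)\check e(\nu z).
\]
Let $0\neq v\in3\OO$, and let $u$ be primary and coprime to $v$. Let $K\ge1$, and let $W_K$ be smooth, supported in $[1,2]$, with $W_K^{(j)}\ll_jK^j$. As in \cite{Du}, put
\[
\mathscr P_f(X,v,u;W_K)=\sum_{\lambda^3\nu\equiv u\ (v)}\rho_f(\nu)\Lambda(\lambda^3\nu)W_K\Big(\frac{N(\nu)}X\Big),
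\]
and let $\mathscr P_f(X,v,u)$ be the same sum with the condition $N(\nu)\le X$ in place of the weight. Dunn \cite[Theorem 1.1, Corollary 1.2]{Du} bounded these by $(XKN(v))^\varepsilon K^8N(v)^4X^{33/34}$ and, for fixed $v$, by $X^{577/578+\varepsilon}$.

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ such that, for $X\geq 2$,
\[
\mathscr P_f(X,v,u;W_K)\ll_f KN(v)^{1/2}X^{5/6-\delta}.
\]
\end{theorem}

\begin{theorem}\label{sharp}
For $\varepsilon>0$ we have $\mathscr P_f(X,v,u)\ll_{\varepsilon,f,v}X^{11/13+\varepsilon}$.
\end{theorem}

Both theorems are unconditional, and remain true if proper prime powers are omitted. By \cite{O1}, the analogue of Theorem \ref{main} for the theta function is false. Our $\delta$ is very small and we have not computed it. We do not determine the true order of these sums, and we do not reach $5/6$ for the sharp cutoff.

The theorems follow from four estimates for a mean square, which we now define. The symbol $\la$ hides arbitrarily small powers of the parameters (see \S\ref{conv}). A \emph{sequence of length $M$} is a function $\alpha\la1$ on primary elements, supported on $N(m)\asymp M$. It is \emph{squarefree} if it is supported on squarefree $m$. Put
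\[
(\alpha\circledast\beta)(m)=\sum_{ab=m,\ (a,b)=1}\alpha(a)\beta(b).
\]
Let $\rho(n)$, $0\ne n\in\OO$, be the vector formed by the Fourier coefficients of the $\Gamma$-translates of $f$, as in \eqref{fourier}. A \emph{row} is a tuple $\rr=(n,d,r,e_1,e_2,c)$, where $n,d\in\OO\setminus\{0\}$, the elements $r,e_1,e_2$ are primary with squarefree product, $(n,e_1)=1$, and $c$ is a primary class modulo $9$. Set $H(\rr)=N(nd^2e_1e_2^3)$ and
\begin{align}
L_\rr(\alpha)&=N(e_2)^{1/2}\sum_{m\equiv c\ (9)}\alpha(re_1e_2m)\ov{\chi_m}(de_1e_2^2)\rho(nrm),\label{row}\\
\E(\alpha,Y)&=\int_{\mathbb R}\sum_{H(\rr)\le Y}|L_\rr(\alpha N^{i\theta})|^2\frac{d\theta}{(1+\theta^2)^{A_0}},\label{E}
\end{align}
where $A_0$ is a sufficiently large absolute constant. The reader may think of $\E(\alpha,Y)$ as $\sum_{N(n)\le Y}|\sum_m\alpha(m)\rho(nm)|^2$. The other rows make the functional equation exact. A sequence of length $M$ has \emph{bias at most $\Omega$} if
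\begin{equation}\label{bias}
\E(\alpha,Y)\la MY+\Omega M^{5/3}Y^{2/3}\qquad(Y\ge1).
\end{equation}
If $\alpha$ depends on a parameter $t$, we add the words \emph{on average} when \eqref{bias} holds after averaging over $t$.

\begin{prop}\label{chain}
Let $\alpha,\beta$ be squarefree sequences of lengths $A,B$. If $\beta$ has bias at most $\Omega$, then $\alpha\circledast\beta$ has bias at most $\Omega+(A/B)^{1/3}$. The same is true on average. Moreover, $\alpha$ has bias at most $A^{1/3}$.
\end{prop}

Let $\xi(m)=\psi(m)N(m)^{it}$, with $\psi$ a Dirichlet character modulo $v$, and put $Q=N(v)(1+|t|)$. For $j\in\{1,2\}$ and $V\in C_c^\infty((0,\infty)^j)$, a \emph{$j$-fold smooth sequence} is one of the form
\begin{equation}\label{smooth}
\sigma_{M_1,\dots,M_j}(m)=\mu^2(m)\xi(m)\sum_{m_1\cdots m_j=m}V\Big(\frac{N(m_1)}{M_1},\dots,\frac{N(m_j)}{M_j}\Big).
\end{equation}
Below, $\delta_1,\delta_2,C_0$ are positive absolute constants.

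\begin{prop}\label{one}
The sequence $\sigma_M$ has bias at most $\min\{Q^{2/3},QM^{-\delta_1}\}$. For fixed $v$ and $T\ge1$, it has bias at most $T^{1/6}$ on average over $|t|\le T$.
\end{prop}

\begin{prop}\label{two}
The sequence $\sigma_{M_1,M_2}$ has bias at most $Q(M_1M_2)^{-\delta_2}$.
\end{prop}

\begin{prop}\label{short}
Let $\alpha,\beta$ be squarefree sequences of lengths $A$ and $B\ge A^{C_0}$, and let $M=AB$. Then $\E(\alpha\circledast\beta,Y)\la MY$ for $Y\gg M^2A^{-1/112}$.
\end{prop}

\subsection{Brief sketch of the method}
\subsubsection{Reaching $5/6$}
After completion, the Dirichlet series of $n\mapsto\langle\rho(m_1n),\rho(m_2n)\rangle$ has conductor $N(m_1m_2)$, and its root number is a function of $m_1$ times a function of $m_2$. It therefore reflects $Y$ to $M^2/Y$ in $\E(\alpha,Y)$, as Poisson summation does in Heath-Brown's cubic large sieve \cite{HB2}. We cannot run Heath-Brown's recursion without loss, because we have no good bound for rows in which $n$ is a square. We use positivity instead. The Hecke relation at $\varpi^3$ shows that $\E(\alpha,Y)$ grows at least like $Y^{1/3}$. Applied between two reflections, this shows that its off-diagonal part grows at most like $Y^{2/3}$, and Proposition \ref{chain} follows. The idea of amplifying a mean square by repeating its rows along perfect powers is borrowed from \cite{O2}, where sixth powers are used for sextic characters.

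\subsubsection{Passing $5/6$}
Proposition \ref{chain} preserves a saving as long as each new factor is much shorter than the product already formed. Cuspidality gives a saving for one smooth factor. The difficult case is that of two smooth factors of equal length. We write such a sum as the constant term of the product of a metaplectic form and a bounded non-metaplectic function, and amplify in the manner of Venkatesh \cite{Ve}. If no factor is long, we use the decay of matrix coefficients that comes from the Shimura correspondence.

\subsection{Conventions}\label{conv}
All lengths and conductors lie between $P^{-O(1)}$ and $P^{O(1)}$ for a large parameter $P$, and $A\la B$ means $|A|\ll_\varepsilon P^\varepsilon B$ for all $\varepsilon>0$. Terms that are $O(P^{-B})$ for every $B$ are dropped. Constants may depend on $f$, and on the support and finitely many derivatives of $V$. Exponents written $O(1)$ on other parameters are absolute. Divisors of primary elements are primary, $\varpi$ is a primary prime, and $\rad(n)$ is the product of the primary primes dividing $n$. The symbols $\langle\cdot,\cdot\rangle$ and $|\cdot|$ refer to the Hermitian structure on column vectors.

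\section{Preliminaries and background}

\subsection{Cubic symbols and Gauss sums}
Cubic reciprocity states that $\chi_a(b)=\chi_b(a)$ for primary $a,b$. With the supplementary laws, it shows that $m\mapsto\chi_m(n)$ is periodic modulo $9\rad(n)$. The normalised Gauss sum $\widetilde g(m)=N(m)^{-1/2}\sum_{x\,(m)}\chi_m(x)\check e(x/m)$ satisfies
\begin{equation}\label{gauss}
|\widetilde g(m)|=\mu^2(m),\qquad \widetilde g(ab)=\widetilde g(a)\widetilde g(b)\ov{\chi_a}(b).
\end{equation}
See \cite[\S2.1]{Du}.

\subsection{Cubic metaplectic forms}
Put $D_m=\mat m001$, $T^x=\mat1x01$ and $(\phi|g)(w)=\phi(gw)$. We view functions on $\mathbb H^3$ as functions on $\operatorname{PGL}_2(\C)$, with $(z,y)$ corresponding to $T^zD_y$. An integral sign with no domain denotes the mean value over a sufficiently deep congruence quotient. It is invariant under $\operatorname{GL}_2(\mathbb Q(\omega))$ and defines the norm $\|\cdot\|_2$.

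The subgroups $\Gamma_0(q)$ and $\Gamma^0(q)$ of matrices $\gamma=\mat abcd\in\Gamma$ are defined by $q\mid c$ and $q\mid b$, and $\Gamma_9(q)=\Gamma_0(q)\cap\Gamma(9)$. For $9\mid C$, a function has \emph{level $C$} if it transforms by $\kappa$ under $\Gamma(C)$. It has \emph{type $q$} if it transforms under $\Gamma_9(q)$ by $\kappa(\gamma)\psi_0(a)$, for some Dirichlet character $\psi_0$ modulo $9q$.

The group $\Gamma$ is generated by $\SL_2(\mathbb Z)$ and $\operatorname{diag}(\omega,\omega^2)$. Hence the restriction of $\kappa$ to $\Gamma(9)$ is invariant under conjugation by $\Gamma$. For primary $m$, reciprocity gives
\begin{equation}\label{conj}
\kappa(D_m\gamma D_m^{-1})=\kappa(\gamma)\ov{\chi_m}(a)=\kappa(\gamma)\chi_m(d),\qquad\gamma\in\Gamma_9(m).
\end{equation}

The $\Gamma$-translates of $f$ span a finite dimensional space $\mathcal V$ of cusp forms of level $9$. Let $\ff$ be a column vector formed by an orthonormal basis, with first entry proportional to $f$. Then $\ff|\gamma=\varrho(\gamma)\ff$ for a unitary representation $\varrho$ of $\Gamma$ equal to the scalar $\kappa$ on $\Gamma(9)$. With $e_9(z)=\check e(z/9\lambda)$ and $\K(x)=K_{\tau_f-1}(4\pi x/|9\lambda|)$, write
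\begin{equation}\label{fourier}
\ff(z,y)=\sum_{0\ne n\in\OO}\rho(n)\,y\K(|n|y)e_9(nz).
\end{equation}
Thus $\rho_f(\lambda^{-3}m)$ is a constant times the first entry of $\rho(-3m)$.

\begin{lemma}\label{rep}
Let $\varrho'$ be a representation of $\Gamma$ equal to the scalar $\kappa$ on $\Gamma(9)$. If $q_1\equiv q_2\pmod 9$ are primary and $\gamma\in\Gamma_0(q_1q_2)$, then
\[
\varrho'(D_{q_2}\gamma D_{q_2}^{-1})=\ov{\chi_{q_1}}\chi_{q_2}(d)\,\varrho'(D_{q_1}\gamma D_{q_1}^{-1}).
\]
\end{lemma}
\begin{proof}
The two conjugates are congruent modulo $9$, so their images differ by a scalar, which is a character of $\Gamma_0(q_1q_2)$. It has the stated value on $\Gamma_9(q_1q_2)$ by \eqref{conj}, and it is $1$ on upper and lower triangular unipotent matrices. These generate the group.
\end{proof}

For $n\neq0$ and $\phi$ invariant under $T^{9\OO}$, put
\[
U_n\phi=N(n)^{-1/2}\sum_{j\in9\OO/9n\OO}\phi|D_n^{-1}T^j.
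\]
The $k$th coefficient of $U_n\ff$ is $\rho(nk)$.

\begin{lemma}\label{orth}
Let $\phi,\phi'$ be bounded, of level $C$, and invariant under $T^{9\OO}$. Let $h,n$ be primary and coprime to $C$.
\begin{enumerate}
\item If $h$ is cubefree, then $\|U_h\phi\|_2=\|\phi\|_2$. If also $h\mid n$, then
\[
\Big|\int\langle\phi|D_n,\phi'\rangle\Big|\le N(h)^{-1/2}\|\phi\|_2\|\phi'\|_2.
\]
\item If $h$ is squarefree and $\Phi$ is bounded and $\Gamma(C)$-invariant, then
\[
\int\langle U_h\phi,U_h\phi'\rangle\Phi=\int\big(\langle\phi,\phi'\rangle|D_h^{-1}\big)\Phi.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The cross terms in $\|U_h\phi\|_2^2$ are multiples of $\int\langle\phi|T^x,\phi\rangle$, where $x$ has denominator $c\mid h$, $c\ne1$. The matrix $T^x$ is proportional to $\gamma_1D_{c^2}\gamma_2$ with $\gamma_i\in\Gamma$. By \eqref{conj}, the functions $\phi|\gamma_1D_{c^2}$ and $\phi|\gamma_2^{-1}$ transform by different characters of $\Gamma_0(c^2)\cap\Gamma(C)$, so they are orthogonal. For the inequality, apply Cauchy--Schwarz to
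\[
\int\langle\phi,\phi'|D_n^{-1}\rangle=N(h)^{-1/2}\int\langle\phi,(U_h\phi')|D_{n/h}^{-1}\rangle.
\]

(2) The terms $j=j'$ give the right side. Suppose that $j\not\equiv j'$ modulo some $\varpi\mid h$. Choose $x$ with $\chi_\varpi(x)=\omega$, and $\gamma\in\Gamma(Ch/\varpi)$ having the row vectors $(1,j),(1,j')$ as eigenvectors modulo $\varpi$, with eigenvalues $x,x^{-1}$. By \eqref{conj}, $\gamma$ multiplies $\langle\phi|D_h^{-1}T^j,\phi'|D_h^{-1}T^{j'}\rangle\Phi$ by $\omega^2$. Its integral therefore vanishes.
\end{proof}

\begin{lemma}\label{twist}
Let $n\ne0$ and let $\eta$ be a Dirichlet character modulo $D$. The form $U_n\ff\otimes\eta$ with coefficients $\rho(nk)\eta(k)$ has type $\rad(n)D^2$, and
\[
\|U_n\ff\otimes\eta\|_2^2\le\|U_n\ff\|_2^2\ll N(n/\rad(n)).
\]
The form $U_n\ff$ has multiplier $\kappa(\gamma)\chi_a(n)$. For squarefree primary $l$,
\begin{equation}\label{RS}
\sum_{N(k)\le B}|\rho(l^2k)|^2\ll_\varepsilon N(l)^\varepsilon(B+N(l)).
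\end{equation}
\end{lemma}
\begin{proof}
For $\gamma\in\Gamma_9(\rad(n))$ we have $D_n^{-1}T^j\gamma=\gamma'D_n^{-1}T^{j'}$, where $j\mapsto j'$ is a permutation and $\gamma'\in\Gamma(9)$ has first column $(a+jc,nc)$. Periodicity of the symbol gives $\kappa(\gamma')=\kappa(\gamma)\chi_a(n)$. The twist is a combination of translates by $T^x$ with $x\in9D^{-1}\OO$. If $\gamma\in\Gamma_9(\rad(n)D^2)$, then $T^x\gamma=\gamma''T^{d^2x}$, where $\gamma''$ has first column $(a+cx,c)$ and the same multiplier as $\gamma$. The twist thus acquires the extra multiplier $\eta(d)^2$. Twisting is a contraction by Parseval's identity for these translations. The bound for $\|U_n\ff\|_2$ follows from Lemma \ref{orth}(1) for $U_{\rad(n)}$ and the triangle inequality for $U_{n/\rad(n)}$.

Modulo translations, a point of $\mathbb H^3$ has $O(1+B/N(l))$ images of height at least $B^{-1/2}$ under $\Gamma_9(l)$. Indeed, the bottom rows concerned have length at most $B^{1/4}$ for a unimodular Hermitian form, and their mutual determinants are nonzero multiples of $l$. So their directions are $\gg|l|B^{-1/2}$ apart in $\mathbb P^1(\C)$. Integrating $|U_{l^2}\ff|^2$ over $y\ge B^{-1/2}$ and using Lemma \ref{orth}(1) gives \eqref{RS}.
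\end{proof}

\subsection{Hecke operators and the cubic Shimura lift}
For $F$ of type $q$ and $\varpi\nmid q$, put
\[
\T_\varpi F=N(\varpi)^{-3/2}\sum_{\gamma\in\Gamma_9(q\varpi^3)\backslash\Gamma_9(q)}\ov{\kappa(\gamma)\psi_0(a)}\,F|D_{\varpi^3}\gamma.
\]
Suppose that $\varpi\equiv1\pmod9$. Write $D_{\varpi^3}\gamma=\gamma'\mat{\varpi^i}{x}0{\varpi^{3-i}}$ with $\varpi^i=(c,\varpi^3)$ and $9\mid x$. Then $\gamma'$ has first column $(\varpi^{3-i}a,c/\varpi^i)$, and $xac/\varpi^i\equiv1\pmod\varpi$ if $i=1,2$. Hence
\begin{equation}\label{hecke}
\T_\varpi F=N(\varpi)^{-3/2}\sum_{i=0}^3\psi_0(\varpi)^{3-i}\sum_{x\in9\OO/9\varpi^{3-i}\OO}\chi_\varpi(x)^i\,F\big|\mat{\varpi^i}{x}0{\varpi^{3-i}},
\end{equation}
where $\chi_\varpi(x)^i$ means $1$ for $i=0,3$.

On forms of level $9$, every $\T_\varpi$ commutes with $\Gamma=\Gamma_0(\varpi^3)\Gamma(9)$, by Lemma \ref{rep} and the congruence $\varpi^3\equiv1\pmod 9$. By linearity we may take $f$ to be a Hecke eigenform, so that $\T_\varpi\ff=a_f(\varpi)\ff$. The cubic Shimura correspondence (\cite{Fl}, \cite[Theorem 3.4]{P2}; see \cite[\S3.2]{Du}) shows that $\Re\tau_f=1$, and that the $a_f(\varpi)$ are the unitarily normalised Hecke eigenvalues of an ordinary cusp form on $\Gamma$. Therefore, for large $R$,
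\begin{equation}\label{eigen}
|a_f(\varpi)|\le2N(\varpi)^{7/64},\qquad\sum_{\substack{N(\varpi)\le R\\ \varpi\equiv1\ (9)}}|a_f(\varpi)|^2\gg\frac R{\log R}.
\end{equation}
The first bound is from \cite{BB}. The second is the prime number theorem for the Rankin--Selberg $L$-function and its twists modulo $9$, which have no zeros on $\Re s=1$ \cite{Sh}.

Comparing coefficients in \eqref{hecke} gives, for $\varpi\equiv1\pmod9$ and $\varpi\nmid k$,
\begin{equation}\label{relation}
a_f(\varpi)\rho(k)=\rho(\varpi^3k)+\epsilon_\varpi N(\varpi)^{-1/2}\ov{\chi_\varpi}(k)\rho(\varpi k),\qquad|\epsilon_\varpi|=1.
\end{equation}
For unit vectors $\phi,\phi'\in\mathcal V$ and primary $n$ we also have
\begin{equation}\label{decay}
\Big|\int(\phi|D_n)\ov{\phi'}\Big|\le\prod_{\varpi^3\|n}|a_f(\varpi)|N(\varpi)^{-3/2}.
\end{equation}
To see this, move $D_{n/\varpi^3}$ to the second factor, average $\phi|D_{\varpi^3}$ over $\Gamma(9n/\varpi^3)$, and repeat. Finally, by \cite{BB} and \cite{COU}, square integrable $\Gamma(C)$-invariant functions satisfy
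\begin{equation}\label{mixing}
\int(\Phi|D_n)\Phi'=\int\Phi\int\Phi'+O_\varepsilon\big(N(n)^{-25/64+\varepsilon}\|\Phi\|_2\|\Phi'\|_2\big),\qquad(n,C)=1,
\end{equation}
uniformly in $C$.

\subsection{Constant terms}
Let $\Xi_0(y)$ be the mean of $\Xi(T^zD_y)$ over $z\in\C/9\OO$. Let $\mathcal S(\Xi)$ be the sum of the $L^2$-norms of the right derivatives of $\Xi$ of order at most $4$, in a fixed basis of the Lie algebra.

\begin{lemma}\label{horo}
Let $\Xi$ be smooth and of type $q$, with $\Xi$ and its right derivatives bounded. Then $\Xi_0(y)=c_\Xi y^{2/3}+y\,\uu_\Xi(\log y)$ for a constant $c_\Xi$, where
\[
\int_{\mathbb R}(1+\tau^2)^2|\widehat{\uu}_\Xi(\tau)|^2d\tau\ll_\varepsilon N(q)^{1+\varepsilon}\mathcal S(\Xi)^2.
\]
If $\kappa$ is omitted from the multiplier, the same holds with $\int\Xi$ in place of $c_\Xi y^{2/3}$.
\end{lemma}
\begin{proof}
Use the spectral decomposition \cite{MW}. Cubic Eisenstein series on congruence subgroups have no pole in $\Re s>1$ other than $s=4/3$ \cite[Chapter II]{KP}. So the discrete part of $\Xi$ has constant term $c_\Xi y^{2/3}$. Without $\kappa$, the residual spectrum consists of constants. Since the scattering operator is unitary, the constant term is an absolutely bounded map from the continuous spectrum to $L^2(y^{-3}dy\,dk)$, $k\in\operatorname{SU}_2$, when the quotient has its unnormalised measure. The volume of the quotient is $\ll N(q)^{1+\varepsilon}$. Apply this to the derivatives of $\Xi$ and use Sobolev's inequality on $\operatorname{SU}_2$.
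\end{proof}

\section{First properties of the mean square}
Let $\alpha$ have length $M$. From \eqref{E} we get $\E(\alpha N^{i\tau},Y)\ll(1+\tau^2)^{A_0}\E(\alpha,Y)$. By Mellin inversion and Minkowski's inequality, multiplying $\alpha$ by a fixed smooth function of $N(m)/M$ therefore increases $\E$ by at most a constant factor. Mellin inversion of a cutoff equal to $1$ on the support of $\alpha$ gives
\begin{equation}\label{point}
\Big|\sum_m\alpha(m)\rho_f(\lambda^{-3}m)\Big|^2\ll\E(\alpha,9).
\end{equation}
For fixed $d,e_1,e_2$, the divisor bound and \eqref{RS} give
\begin{equation}\label{triv}
\sum_{n,r:\ H(\rr)\le Y}\ \sum_{N(re_1e_2m)\ll M}|\rho(nrm)|^2\la\frac{MY}{N(de_1e_2^2)^2}.
\end{equation}
By Cauchy--Schwarz, $\E(\alpha,Y)\la M^2Y$, and the rows with $N(r)>R$ contribute $\la M^2Y/R$. The mean value theorem for Dirichlet polynomials gives instead
\begin{equation}\label{mvt}
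\frac1T\int_{-T}^T\E(\alpha N^{it},Y)\,dt\la MY(1+M/T).
\end{equation}

\begin{lemma}\label{cauchy}
Let $\alpha,\beta$ be sequences, with $\alpha$ of length $A$. Suppose that each squarefree $e$ divides $\la J/N(e)$ elements of the support of $\alpha$, as is always the case with $J=A$. Then $\E(\alpha\circledast\beta,Y)\la J\,\E(\beta,O(AY))$.
\end{lemma}
\begin{proof}
Write $re_1e_2m=ab$ in \eqref{row}. Factor $r=r'r''$ and $e_i=e_i'e_i''$ according as the primes divide $a$ or $b$, so that $a=r'e_1'e_2'a'$ and $b=r''e_1''e_2''b'$. Detect $(a,b')=1$ by M\"obius inversion over $k\mid a$, $k\mid b'$. For fixed $a$ and $k$, the sum over $b'$ is a bounded multiple of $N(e_2')^{1/2}L_{\rr'}(\beta)$, where
\[
\rr'=(nr'a',\ de_1'e_2'^2,\ r''k,\ e_1'',\ e_2'',\ c'),\qquad H(\rr')=N(a)H(\rr).
\]
Cauchy--Schwarz in $a$ costs $\la J/N(e_2')$, and each $\rr'$ arises $\la1$ times.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{sharp}}
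Here we assume Propositions \ref{chain}--\ref{short} and take $P=X$. By \eqref{RS} and Cauchy--Schwarz, proper prime powers contribute $\la X^{3/4}$, so we may replace $\Lambda$ by $\mu^2\Lambda$. Heath-Brown's identity \cite{HB1} states that, for $N(m)\le z^J$,
\[
\Lambda(m)=\sum_{j=1}^J(-1)^{j-1}\binom Jj\sum_{\substack{m_1\cdots m_{2j}=m\\N(m_1),\dots,N(m_j)\le z}}\mu(m_1)\cdots\mu(m_j)\log N(m_{2j}).
\]
Take $z\asymp X^{1/J}$, insert smooth dyadic partitions, detect the progression by characters $\psi$ modulo $v$, and apply Mellin inversion to the weight. We are left with averages of $\la1$ sums
\[
S(\xi)=\sum_m(\alpha_1\circledast\cdots\circledast\alpha_k)(m)\rho_f(\lambda^{-3}m),\qquad 2\le k\le2J.
\]
The $\alpha_i$ are squarefree, of lengths $M_1\ge\dots\ge M_k$ with product $\asymp X$. Each is either $1$-fold smooth with character $\xi$, or has length $\ll X^{1/J}$. If the product has bias at most $\Omega$, then \eqref{point} gives
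\begin{equation}\label{final}
|S(\xi)|^2\la X+\Omega X^{5/3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $K,N(v)\le X$. Fix $\eta_0=1/(10C_0+10)$, $\eta=\eta_0/1000$ and $J\ge2/\eta$.

Suppose first that $M_1>X^\eta$, so that $\alpha_1$ is smooth. Then $\alpha_1\circledast\alpha_2$ has bias at most $QX^{-\eta'}$ for an absolute $\eta'>0$. This follows from Proposition \ref{two} if $\alpha_2$ is smooth. Otherwise $M_2\ll M_1^{1/2}$, and it follows from Propositions \ref{chain} and \ref{one}. For $i\ge3$ we have $M_i/(M_1\cdots M_{i-1})\ll X^{-\eta}$, so each further factor adds at most $X^{-\eta/3}$ to the bias.

Suppose next that $M_1\le X^\eta$. We can select disjoint subproducts $\alpha,\beta$ of lengths $A,B$ with
\[
X^{\eta_0}\le A\le X^{\eta_0+\eta},\qquad X^{1/3+\eta}\le M=AB\le X^{1/3+2\eta}.
\]
Then $B\ge A^{C_0}$ and $M^3/X\le A^{1/112}$. By \eqref{point}, Lemma \ref{cauchy} and Proposition \ref{short},
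\[
|S(\xi)|^2\la\frac XM\,\E\big(\alpha\circledast\beta,O(X/M)\big)\la\frac{X^2}M\le X^{5/3-\eta}.
\]

In both cases $S(\xi)\ll Q^{1/2}X^{5/6-2\delta}$ for an absolute $\delta>0$. By Cauchy--Schwarz and Plancherel, the Mellin transform of $W_K$ satisfies $\int|\widetilde W_K(it)|(1+|t|)^{1/2}dt\ll K$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Smooth the cutoff over an interval of length $X/T_0$, where $T_0=X^{2/13}$. By Corollary \ref{interval} below and Cauchy--Schwarz, the error is $\la X^{11/13}$. Each smooth dyadic piece of the new weight has Mellin transform $\ll_B(1+|t|)^{-1}(1+|t|/T_0)^{-B}$. Take $J\ge1/\varepsilon$ and $1\le T\le X^\varepsilon T_0$. By Propositions \ref{one} and \ref{chain}, the sequence $\alpha_1$, and then the whole product, has bias at most $X^\varepsilon T^{1/6}$ on average over $|t|\le T$. Now \eqref{final} bounds the smoothed sum by $X^{5/6+O(\varepsilon)}T_0^{1/12}=X^{11/13+O(\varepsilon)}$.
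\end{proof}

\section{A functional equation for convolutions}
Let $m_1\equiv m_2\pmod9$ be primary and squarefree. Put
\[
b=(m_1,m_2),\qquad m_i=bq_i,\qquad q=q_1q_2,\qquad\chi=\ov{\chi_{q_1}}\chi_{q_2}.
\]
The character $\chi$ is primitive modulo $q$, and trivial on units and on $\lambda$. For $\Re s>1$ define
\[
Z(s;m_1,m_2)=L(2s,\chi)\sum_{e_1e_2\mid b}N(e_2)\chi(e_1e_2^2)\sum_{(n,e_1)=1}\frac{\langle\rho(nm_1/e_1e_2),\rho(nm_2/e_1e_2)\rangle}{N(ne_1e_2^3)^s}.
\]

\begin{prop}\label{FE}
Let $G(s)=c_1^s\Gamma(s)^2\Gamma(s+\tau_f-1)\Gamma(s-\tau_f+1)$, for a suitable absolute $c_1>0$. Then $G(s)Z(s;m_1,m_2)$ is entire, except for simple poles at $0$ and $1$ when $m_1=m_2$. It is bounded in vertical strips away from the poles, and
\[
G(s)Z(s;m_1,m_2)=\ov{\widetilde g(m_1)}\,\widetilde g(m_2)N(m_1m_2)^{1/2-s}G(1-s)Z(1-s;m_2,m_1).
\]
The residue of $Z(s;m,m)$ at $s=1$ is $O_\varepsilon(N(m)^\varepsilon)$.
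\end{prop}

The proof occupies the next three subsections.

\subsection{Removing the common factor from the level}
Let
\[
\HH=(U_b\ff)|D_b^{-1}=N(b)^{-1/2}\sum_{j\in9\OO/9b\OO}\ff\big|\mat1{jb}0{b^2}.
\]
Its entries are orthonormal by Lemma \ref{orth}. By Lemma \ref{twist} and \eqref{conj}, it transforms under $\Gamma^0(b)\cap\Gamma(9)$ by $\kappa(\gamma)\ov{\chi_b}(a)$. In fact it is a multiple of the projection of $\ff|D_{b^2}^{-1}$ onto this character. The projection commutes with $\Gamma^0(b)$, and the entries of $\ff|D_{b^2}^{-1}$ span a $\Gamma^0(b^2)$-stable space. Hence the entries of $\HH$ span a space stable under $\Gamma^0(b^2)(\Gamma^0(b)\cap\Gamma(9))=\Gamma^0(b)$. So $\HH|\gamma=\ov{\chi_b}(a)\varrho'(\gamma)\HH$ on $\Gamma^0(b)$, with $\varrho'$ unitary. We extend $\varrho'$ to $\Gamma=\Gamma^0(b)\Gamma(9)$ by making it $\kappa$ on $\Gamma(9)$.

For a primitive row vector $x$ modulo $b$, put $\GG_x=\varrho'(\gamma)^{-1}\HH|\gamma$, where $\gamma\in\Gamma$ has top row congruent to $x$. This is well defined, and
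\begin{equation}\label{Gx}
\GG_{kx}=\ov{\chi_b}(k)\GG_x,\qquad\GG_x|\gamma=\varrho'(\gamma)\GG_{x\gamma}\qquad((k,b)=1,\ \gamma\in\Gamma).
\end{equation}
Define
\[
\Psi_{12}=\sum_{x\in\mathbb P^1(\OO/b)}\big\langle\GG_{xD_{q_2}^{-1}}|D_{q_2},\ \GG_{xD_{q_1}^{-1}}|D_{q_1}\big\rangle,
\]
and define $\Psi_{21}$ by exchanging $q_1$ and $q_2$. Lemma \ref{rep} gives $\Psi_{12}|\gamma=\chi(d)\Psi_{12}$ on $\Gamma_0(q)$. With $W=\mat0{-1}q0$ and $S=\mat0{-1}10$ we have $D_{q_2}W=q_2SD_{q_1}$ and $D_{q_2}^{-1}S=q_2^{-1}WD_{q_1}^{-1}$. Thus \eqref{Gx} gives
\[
\GG_{xD_{q_2}^{-1}}|D_{q_2}W=\chi_b(q_2)\varrho'(S)\GG_{xWD_{q_1}^{-1}}|D_{q_1}.
\]
The same holds with the indices exchanged, so
\begin{equation}\label{fricke}
\Psi_{12}|W=\chi(b)\Psi_{21}.
\end{equation}

\subsection{The constant term}
For $b=b_0e$, let $x_e$ be congruent to $(1,0)$ modulo $b_0$ and to $(0,1)$ modulo $e$. We claim that
\begin{equation}\label{cusp}
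\GG_{x_e}(z,y)=\sum_{e_1e_2=e}\frac{N(e_2)^{1/2}}{N(b_0)^{1/2}}\,\mathsf U_{e_1,e_2}\sum_n\chi_{e_1}(n)\rho(b_0n)\,y\K\Big(\Big|\frac{ne_2^2}{b_0}\Big|y\Big)e_9\Big(\frac{ne_2^2z}{b_0}\Big)
\end{equation}
for certain unitary matrices $\mathsf U_{e_1,e_2}$. To compute $\GG_{x_e}$, use $\gamma=\mat a{a'}cd\in\Gamma(9b_0^2)$ with $e^2\mid a$ and $a'\equiv1\pmod e$. If $(j,e)=e_2$, then
\[
\mat1{jb}0{b^2}\gamma=\gamma_j\mat{e_1e_2^2}{k_j}0{b_0^2e_1},\qquad\gamma_j=\mat{a_j}{*}{b_0^2e_1c}{*}\in\Gamma(3),\qquad a_j=\frac{a+jbc}{e_1e_2^2}.
\]
Here $9\mid k_j$ and $a_jk_j\equiv a'+jbd\pmod{b_0^2e_1}$. For fixed $e_2$, the classes of $\gamma_j$ modulo $9$ and of $a_j$ modulo $9b_0c$ do not depend on $j$. So $\varrho(\gamma_j)$ is a fixed unitary matrix times $\chi_{e_1}(a_j)=\ov{\chi_{e_1}}(k_j)$. Also $k_j$ runs once through the classes of $9b_0\OO/9b_0^2e_1\OO$ coprime to $e_1$. Inserting \eqref{fourier} and evaluating the Gauss sum modulo $e_1$ gives \eqref{cusp}.

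The points of $\mathbb P^1(\OO/b)$ are the $x_eT^j$ with $e\mid b$ and $j\in9\OO/9b_0\OO$. By \eqref{Gx},
\[
\GG_{x_eT^jD_{q_i}^{-1}}|D_{q_i}=\chi_{b_0}(q_i)\GG_{x_e}|D_{q_i}T^j.
\]
A frequency in \eqref{cusp} determines $e_2$, also after multiplication by $q_i$. The unitary matrices therefore cancel in the constant term of $\Psi_{12}$. Since $\chi(b_0)\ov\chi(e_1)=\chi(b)\chi(e_1e_2^2)$, that constant term is
\begin{equation}\label{CT}
\chi(b)|q|y^2\sum_{b_0e_1e_2=b}N(e_2)\chi(e_1e_2^2)\sum_{(n,e_1)=1}\langle\rho(b_0q_1n),\rho(b_0q_2n)\rangle\,\K\Big(\Big|\frac{nqe_2^2}{b_0}\Big|y\Big)^2.
\end{equation}

\subsection{Unfolding}
For $w=(z,y)$ put $\mathcal Q_w(c,d)=(|cz+d|^2+|c|^2y^2)/y$ and
\[
\Theta(x,w,\chi)=\sum_{c,d\in\OO}\chi(d)\exp\big(-2\pi x\mathcal Q_w(qc,d)/\sqrt3\big).
\]
Poisson summation for the pairing $\check e((cd'-dc')/\lambda)$ gives
\[
\Theta(x,w,\chi)=\epsilon|q|^{-3}x^{-2}\,\Theta(x^{-1}|q|^{-3},Ww,\ov\chi),\qquad\epsilon=\ov{\widetilde g(q_1)}\,\widetilde g(q_2).
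\]
Let $E^*(w,s,\chi)=\int_0^\infty(\Theta(x,w,\chi)-\chi(0))x^{2s-1}dx$. It continues to an entire function if $q\ne1$. If $q=1$, it has simple poles at $0$ and $1$ with constant residues. Moreover
\[
E^*(w,s,\chi)=\epsilon N(q)^{3/2-3s}E^*(Ww,1-s,\ov\chi).
\]
Let $I_{12}(s)$ be the integral of $\Psi_{12}E^*(\cdot,s,\chi)$ over $\Gamma_0(q)\backslash\mathbb H^3$ in hyperbolic measure, and define $I_{21}$ likewise. Since $\Psi_{12}$ decays rapidly at the cusps, these integrals have the required analytic properties. By \eqref{fricke},
\[
I_{12}(s)=\epsilon\chi(b)N(q)^{3/2-3s}I_{21}(1-s).
\]
Unfolding, \eqref{CT}, and the formula
\[
\int_0^\infty K_\nu(y)^2y^{2s-1}dy=2^{2s-3}\,\frac{\Gamma(s)^2\Gamma(s+\nu)\Gamma(s-\nu)}{\Gamma(2s)}
\]
show that $I_{12}(s)$ is an absolute constant times $\chi(b)N(q)^{1/2-s}N(b)^sG(s)Z(s;m_1,m_2)$. This gives the functional equation with root number $\epsilon\ov\chi(b)$, which equals $\ov{\widetilde g(m_1)}\widetilde g(m_2)$ by \eqref{gauss}. If $q=1$, the mean of $\Psi_{12}$ is $\#\mathbb P^1(\OO/b)\dim\mathcal V$, which gives the bound for the residue. Proposition \ref{FE} is proved.\qed

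\begin{corollary}\label{interval}
If $1\le T\le X^{1/5}$, then $\sum_{|N(n)-X|\le X/T}|\rho(n)|^2\la X/T$.
\end{corollary}
\begin{proof}
We may assume $T\geq4$. The series $Z(s;1,1)$ has nonnegative coefficients. Sum them against a smooth majorant of the interval and move the contour to $\Re s=-\varepsilon$. The result is $\la X/T+T^4$.
\end{proof}

\section{Reflection and amplification by cubes}
Let $\alpha$ be a squarefree sequence of length $M$, and put $\alpha^*=\ov\alpha\,\widetilde g$. Then $\alpha^{**}=\alpha$.

\begin{lemma}\label{reflect}
For each fixed $\varepsilon>0$,
\[
\E(\alpha,Y)\la MY+\frac YM\,\E(\alpha^*,P^\varepsilon M^2/Y).
\]
\end{lemma}
\begin{proof}
Assume $Y\geq1$. Open $L(2s,\chi)$ as a sum over $d$. We have $\chi(d)\ne0$ exactly when $m_1/e_1e_2$ and $m_2/e_1e_2$ have the same greatest common divisor $r$ with $d$. Hence, for squarefree sequences,
\begin{equation}\label{gram}
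\sum_{m_1\equiv m_2\ (9)}\alpha(m_1)\ov{\beta(m_2)}Z(s;m_1,m_2)=\frac16\sum_{\rr:\ r\mid d}\frac{\langle L_\rr(\alpha),L_\rr(\beta)\rangle}{H(\rr)^s}.
\end{equation}
Take $\beta=\alpha$, integrate against $\Gamma(s)Y^s$, and apply Proposition \ref{FE}. The poles of $\Gamma(s)$ are cancelled by zeros of $Z$. For $\sigma>1$ we find that $\sum_{r\mid d}|L_\rr(\alpha)|^2e^{-H(\rr)/Y}$ is the sum of a term $\la MY$ and
\[
\frac1{2\pi i}\int_{(\sigma)}\frac{\Gamma(1-s)G(s)}{G(1-s)}Y^{1-s}\sum_{\rr:\ r\mid d}\frac{\langle L_\rr(\alpha^*N^{s-1/2}),L_\rr(\alpha^*N^{\ov s-1/2})\rangle}{H(\rr)^s}\,ds.
\]
The gamma quotient is holomorphic for $\Re s>0$ and decays exponentially on vertical lines. Taking $\sigma$ large, we discard $H(\rr)>P^\varepsilon M^2/Y$. For the other rows we move the contour close to $\Re s=0$. Applying this to $\alpha N^{i\theta}$ and integrating over $\theta$ proves the bound for the rows with $r\mid d$. Its first term is in fact $\la Y\sum_m|\alpha(m)|^2$.

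Now apply that bound to each $\alpha_k=\alpha\mathbf 1_{k\mid\cdot}$ and sum over squarefree $k$. A general $L_\rr(\alpha)$ is a unimodular multiple of $L_{\rr'}(\alpha_k)$, where $r'=(r,d)$ and $k=r/r'$. In the other direction, $L_\rr(\alpha_k^*)$ is a bounded multiple of $L_{\rr''}(\alpha^*)$ with $r''=rk/(k,re_1e_2)$. Each $\rr''$ occurs $\la1$ times, and $H$ is unchanged in both cases. Since $\sum_k\sum_m|\alpha_k(m)|^2\la M$, the lemma follows.
\end{proof}

\begin{lemma}\label{cubes}
If $Y\le Y_1$, then $\E(\alpha,Y)\la(Y/Y_1)^{1/3}\E(\alpha,Y_1)$.
\end{lemma}
\begin{proof}
We may assume that $R=(Y_1/Y)^{1/3}\ge P^\varepsilon$. Write $L(n,d,r)$ for $L_\rr(\alpha N^{i\theta})$. Let $\varpi\equiv1\pmod9$ satisfy $N(\varpi)\le R$ and $\varpi\nmid ndre_1e_2$. The terms of \eqref{row} with $\varpi\mid m$ sum to $\zeta L(n,d,\varpi r)$, where $|\zeta|=1$. Applying \eqref{relation} to the other terms gives, with $|\zeta'|=1$,
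\begin{multline*}
a_f(\varpi)\big(L(n,d,r)-\zeta L(n,d,\varpi r)\big)\\
=L(\varpi^3n,d,r)-\zeta L(\varpi^3n,d,\varpi r)+\zeta'N(\varpi)^{-1/2}L(\varpi n,\varpi d,r).
\end{multline*}
The three rows on the right have $H=N(\varpi)^3H(\rr)$. Square and sum over $\varpi$ and $\rr$. Each new row occurs $\la1$ times, and each $\rr$ excludes $\la1$ primes. By \eqref{eigen},
\[
R\,\E(\alpha,Y)\la R^{7/32}\E(\alpha,Y)+\E(\alpha,Y_1).
\]
The first term on the right is absorbed on the left.
\end{proof}

\begin{corollary}\label{criterion}
Let $Y_0>0$. If $\E(\alpha,Y)\la\Omega M^{5/3}Y^{2/3}$ for $1\le Y\le Y_0$, then $\alpha$ has bias at most $\Omega+M^{1/3}Y_0^{-2/3}$.
\end{corollary}
\begin{proof}
Let $Y>Y_0$. Apply Lemma \ref{reflect}, pass from $P^\varepsilon M^2/Y$ to $P^\varepsilon M^2/Y_0$ by Lemma \ref{cubes}, and apply Lemma \ref{reflect} again. This gives
\[
\E(\alpha,Y)\la MY+(Y/Y_0)^{2/3}\big(M^2+\E(\alpha,Y_0)\big).
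\]
Note that $\E(\alpha,Y_0)=0$ if $Y_0<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chain}]
Put $M=AB$. For $Y\le B$, Lemma \ref{cauchy} gives
\[
\E(\alpha\circledast\beta,Y)\la AMY+\Omega M^{5/3}Y^{2/3}\le\big((A/B)^{1/3}+\Omega\big)M^{5/3}Y^{2/3}.
\]
Use Corollary \ref{criterion} with $Y_0=B$. All the inequalities used are linear in $\E$, so they can be averaged. For the last assertion take $Y_0=1/2$.
\end{proof}

\section{Type-I estimates}

\subsection{Removing the squarefree condition}
Let $Z\ge1$. For $\alpha$ as in \eqref{smooth}, define $\alpha^\flat$ by replacing $\mu^2(m)$ with $\sum_{l^2\mid m,\,N(l)\le Z}\mu(l)$. Let $\E_Z$ be the part of $\E$ with $N(re_1)\le Z$.

\begin{lemma}\label{tails}
Suppose that all $j$-fold smooth sequences with character $\xi$ have bias at most $\Omega$. If $\alpha$ is one of them, of length $M$, and $1\le Y\ll M^{11/20}$, then
\[
\E(\alpha,Y)-\E_Z(\alpha,Y)+\E(\alpha-\alpha^\flat,Y)\la(\Omega/Z+M^{-1/60})M^{5/3}Y^{2/3}.
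\]
The same is true on average over $t$.
\end{lemma}
\begin{proof}
Twice below we remove a factor from $m=m_1\cdots m_j$. Each time we distribute it among the $m_i$, put its parts in dyadic ranges, and separate them from $V$ by Mellin inversion. What remains is a smooth sequence that does not depend on the factor.

First let $N(re_1)>Z$, and remove $b=re_1e_2$. In \eqref{row} the character enforces $(m,e_1e_2)=1$, and we detect $(m,r)=1$ by a sum over $k\mid r$. We obtain $N(e_2)^{1/2}$ times the rows $(nr,de_1e_2^2,k,1,1,c')$, with $H\le N(b)Y$, applied to smooth sequences of length $M/N(b)$. Each such row occurs $\la1$ times. Since $N(e_2)\le Y^{1/3}$, the total is $\la MY^{4/3}+\Omega Z^{-1}M^{5/3}Y^{2/3}$, which suffices.

Next write $m=pm'$, with $p$ powerful and $m'$ squarefree and coprime to $p$. The difference of the weights defining $\alpha$ and $\alpha^\flat$ depends only on $p$, and vanishes unless $N(p)>Z^2$. Put $L=M^{7/15}$. For $N(p)\asymp A$ and $N(\rad(p))\le L$, Lemma \ref{cauchy} applies with $J=\min\{L,A^{1/2}\}$, because $\la1$ values of $p$ share a given radical. These terms contribute
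\[
\la LMY+\Omega Z^{-1}M^{5/3}Y^{2/3},
\]
and $LMY\ll M^{5/3-1/60}Y^{2/3}$.

The remaining $m$ are divisible by $l^2$ for a squarefree $l$ with $N(l)>L$. At most $\la M/(LN(e_2))$ of them are divisible by $e_2$. By Cauchy--Schwarz their contribution is $\la M/L$ times the corresponding part of the sums \eqref{triv}. Put $B=M^{1/15}$. The triples with $N(de_1e_2)>B$ contribute $\la MY/B$ to those sums. For each of the $\la B$ other triples, the argument of $\rho$ is divisible by $l'^2$, with $l'$ squarefree and $L/B\le N(l')\ll M^{1/2}$. By \eqref{RS}, such a triple contributes $\la MYB/L+M$. In total we get
\[
\la\frac ML\Big(\frac{MY}B+\frac{MYB^2}L+BM\Big)\ll M^{22/15}Y+M^{8/5},
\]
which suffices.
\end{proof}

\subsection{Voronoi summation and the additive large sieve}
\begin{lemma}\label{head}
We have
\[
\E_Z(\sigma_M^\flat,Y)\la Z^{O(1)}\big(Q^4Y+N(v)^2Y^2\min\{M,Q^4Y\}\big).
\]
\end{lemma}
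\begin{proof}
The bound is polynomial in $t$, so we may absorb $\theta$ into $t$. At a cost of $Z^{O(1)}$, fix $r$, $e_1$ and the sieve variable $l$. Restrict to $N(n)\asymp N_1$, $N(d)\asymp N_2$ and $N(e_2)\asymp N_3$. With $k=nrm$, the sum \eqref{row} becomes
\[
N(e_2)^{1/2}\sum_k\varphi(k)\rho(k)N(k)^{it}V(N(k)/X'),\qquad X'=MN(n)/N(e_1e_2).
\]
Here $|\varphi|\le1$, and $\varphi$ is supported on multiples of $n$ and periodic modulo $\mathfrak c=9vnrde_1e_2l^2$. We have $N(\mathfrak c)\ll\mathfrak C=Z^3N(v)N_1N_2N_3$. By finite Fourier expansion, Parseval and Cauchy--Schwarz, the square of the sum is
\[
\ll\frac{N_3}{N_1}\sum_{x\in9\mathfrak c^{-1}\OO/9\OO}|S(x)|^2,\qquad S(x)=\sum_k\rho(k)e_9(kx)N(k)^{it}V(N(k)/X').
\]
Write $x=\gamma\infty$ and $x'=\gamma^{-1}\infty$, where $\gamma\in\Gamma$ has lower left entry $c\mid\mathfrak c$. Then $\ff(x,y)=\varrho(\gamma)\ff(x',1/(N(c)y))$. Taking Mellin transforms shows that $\mathcal D(s,x)=\sum_k\rho(k)e_9(kx)N(k)^{-s}$ is entire and
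\[
G_1(s)\mathcal D(s,x)=N(c)^{1-2s}G_1(1-s)\varrho(\gamma)\mathcal D(1-s,x'),
\]
where $G_1(s)=c_2^s\prod_\pm\Gamma(s\pm\frac{\tau_f-1}2)$ with $c_2>0$ absolute. Let $N(c)\asymp C$, and insert this into the Mellin integral for $S(x)$. The dual terms with $N(k)>R$ are negligible, where $R\asymp P^\varepsilon C^2(1+|t|)^4/X'$ can be chosen to depend only on the dyadic ranges. For the other terms we move the contour to $\Re s=1/2$, and obtain
\[
|S(x)|^2\ll X'\int_{\mathbb R}\Big|\sum_{N(k)\le R}\frac{\rho(k)e_9(kx')}{N(k)^{1/2+it-i\tau}}\Big|^2|\widetilde V(\tfrac12+i\tau)|\,d\tau.
\]
The points $x'$ have bounded multiplicity and are $\gg1/C$ apart. By the planar large sieve \cite{Hu} and \eqref{RS}, the sum of the right side over all $x$ with $N(c)\asymp C$ is $\la X'(R+C^2\min\{1,R\})$. A given $c$ divides $\mathfrak c$ for $\la\mathfrak C/C$ rows. Since $X'N_3/N_1\ll M$, the total is
\[
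\la M\frac{\mathfrak C}C\big(R+C^2\min\{1,R\}\big).
\]
This is largest for $C\asymp\mathfrak C$. In that case $R\la Z^{O(1)}Q^4Y/M$, and $\mathfrak C\ll Z^3N(v)Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
Put $\Omega_0=Q^{2/3}$, or $\Omega_0=T^{1/6}$ in the averaged case, and let $Y_0=M^{1/2}\Omega_0^{-3/2}$. We claim that for $1\le Y\le Y_0$,
\[
\E_Z(\sigma_M^\flat,Y)\la Z^{O(1)}M^2Y/Y_0\le Z^{O(1)}\Omega_0M^{5/3}Y^{2/3}.
\]
In the first case $M\ge Q^2$, and the claim follows from Lemma \ref{head}. In the averaged case it follows from Lemma \ref{head} if $M\ge T^{5/2}$. If $M<T^{5/2}$, then $Y_0\le T$ and it follows from \eqref{mvt}.

Suppose that all $1$-fold smooth sequences with character $\xi$ have bias at most $\Omega$. Lemma \ref{tails} and Corollary \ref{criterion} allow us to replace $\Omega$ by $Z^{O(1)}\Omega_0+\Omega/Z$. Start from the trivial value $\Omega=P^{O(1)}$ and take $Z=P^\varepsilon$. After $O(1/\varepsilon)$ steps we reach $P^{O(\varepsilon)}\Omega_0$. So the bias is at most $\Omega_0$.

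Now take $Z=M^\eta$, with $\eta>0$ a small absolute constant. For $Y\le M^{11/20}$, Lemmas \ref{tails} and \ref{head} give
\[
\E(\sigma_M,Y)\la Z^{O(1)}Q^6Y^3+(Q^{2/3}/Z+M^{-1/60})M^{5/3}Y^{2/3}\ll Q^6M^{5/3-\eta}Y^{2/3}.
\]
By Corollary \ref{criterion} the bias is at most $Q^6M^{-\eta}$. Finally, $\min\{Q^{2/3},Q^6M^{-\eta}\}\le QM^{-\eta/16}$.
\end{proof}

\section{Two smooth variables}
We prove Proposition \ref{two}. Let $M_1\le M_2$ and $M=M_1M_2$. After separating the variables in $V$, Propositions \ref{chain} and \ref{one} show that $\sigma_{M_1,M_2}$ has bias at most
\begin{equation}\label{apriori}
\min\{Q^{2/3},QM_2^{-\delta_1}\}+(M_1/M_2)^{1/3}.
\end{equation}
Put $Z=M^\eta$, where $\eta>0$ is a small absolute constant to be chosen last. By \eqref{apriori} we may assume that $M$ is large, $Q\le Z$ and $M_2\le ZM_1$.

\subsection{A truncated divisor function}
In this subsection $k,c,c',l$ run over ideals. Let $r_c(m)=\sum_{c'\mid(c,m)}N(c')\mu(c/c')$ be the Ramanujan sum. Put $y_0=c_3M^{-1/2}$, with $c_3$ a large constant, and
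\[
\mathsf d_y(m)=\sum_{N(k)\le Z}\sum_c\frac{r_c(m)}{N(kc)}V\Big(\frac{yN(kc)}{y_0M_1},\frac{yN(m)}{y_0M_2N(kc)}\Big),\qquad\alpha_y=\mu^2\xi\,\mathsf d_y.
\]
Opening the Ramanujan sum gives
\[
\alpha_{y_0}=\sum_{N(l)\ll M_1}\frac{w(l)}{N(l)}\sigma_{M_1/N(l),\,M_2N(l)},\qquad w(l)=\sum_{k\mid l,\ N(k)\le Z}\mu(l/k).
\]
Here $w(1)=1$, and $w(l)=0$ for $1<N(l)\le Z$. The terms with $N(l)>Z$ are acceptable by \eqref{apriori}. By Corollary \ref{criterion}, it is therefore enough to prove
\begin{equation}\label{goal}
\E(\alpha_{y_0},Y)\la QZ^{-1/3}M^{5/3}Y^{2/3}\qquad(1\le Y\le ZM^{1/2}).
\end{equation}

Let $y_1=Z^{1/2}y_0$. Then $\alpha_{y_1}$ is a similar combination of smooth sequences of length $M/Z$. We apply Lemma \ref{tails} termwise, with $\Omega=Q^{2/3}$. It reduces \eqref{goal} to the same bound for $\E_Z(\alpha^\flat_{y_0},Y)$. With \eqref{apriori}, it also gives
\begin{equation}\label{smaller}
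Z^{4/3}\E_Z(\alpha_{y_1}^\flat,Y)\la Z^{4/3}Q^{2/3}(M/Z)^{5/3}Y^{2/3},
\end{equation}
which is acceptable. It remains to compare the two scales.

Fix $\theta$ and absorb $N(m)^{i(t+\theta)}$ into $V$. This changes each $\alpha_yN^{i\theta}$ only by a unimodular constant. The bounds below involve an absolutely bounded number of derivatives of $V$. They thus grow like a fixed power of $1+|\theta|$, which we suppress, since $A_0$ is large.

\subsection{Rows as constant terms}
Let $\varphi$ be the Schwartz function on $\C^2$ whose Fourier transform in the second variable, for the pairing $\check e(xx'/\lambda)$ and its self-dual measure, is
\[
\K(9|x_1x_2|)^{-1}\sum_{N(k)\le Z}\frac1{N(k)}\ov V\Big(\frac{N(k)N(x_1)}{y_0M_1},\frac{N(x_2)}{y_0M_2N(k)}\Big),
\]
where $k$ runs over ideals. The Bessel factor has no zero on the support, because $c_3$ is large. Using representatives in $\SL_2(\C)$, define $E(g)=\sum_{(c,d)=1}\varphi((c,d)D_9^{-1}g)$. This function is $\Gamma(9)$-invariant, right invariant under the diagonal torus of $\operatorname{SU}_2$, and has mean zero because $\int_{\C^2}\varphi=0$. A ball of radius $R$ contains $O(1+R^4)$ primitive vectors of any lattice $\OO^2g$. So $E$ and its derivatives of bounded order are $\ll Z^{O(1)}$. Poisson summation in $d$ gives
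\begin{equation}\label{Efourier}
E(T^zD_{9y})=6y\sum_{m\neq0}\ov{\mathsf d_y(m)}\,\K(9|m|y)^{-1}e_9(mz).
\end{equation}

Fix a row counted by $\E_Z$ and a value $l$ of the sieve variable. Put $b=re_1e_2$ and $l'=l^2/(l^2,b)$, and detect the class modulo $9$ by characters. The corresponding part of $L_\rr(\alpha_y^\flat)$ is a bounded combination, with coefficients independent of $y$, of sums
\[
\Sigma(y)=N(e_2)^{1/2}\sum_{k\in\OO\setminus\{0\}}\rho(nrl'k)\psi_1(k)\mathsf d_y(bl'k),
\]
where $\psi_1$ is a character modulo $9vde_1e_2$. Let
\[
F=N(e_2)^{1/2}N(bl')^{-1/2}(U_{nrl'}\ff\otimes\psi_1)|D_{bl'},\qquad\Xi=F\ov E.
\]
By Lemma \ref{twist} and \eqref{conj}, $F$ has type $q=\rad(nrl')(9vde_1e_2)^2bl'$, and
\[
N(q)\|F\|_2^2\ll Z^{O(1)}N(nd^2e_2^3)\le Z^{O(1)}Y.
\]
Since $F$ is spherical with fixed eigenvalue, $\mathcal S(F)\ll\|F\|_2$. By \eqref{Efourier} we have $\Xi_0(9y)=54y^2\Sigma(y)$. The residual term in Lemma \ref{horo} cancels in the difference below, and so
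\begin{equation}\label{convex}
|\Sigma(y_0)-Z^{2/3}\Sigma(y_1)|^2\ll ZM\|\widehat{\uu}_\Xi\|_1^2,\qquad\|\widehat{\uu}_\Xi\|_1^2\la Z^{O(1)}Y.
\end{equation}

\subsection{Amplification}
Let $Z_1$ be a fixed power of $Z$. Call a row \emph{generic} if $N(de_2)\le Z_1$, the powerful part of $n$ has norm at most $Z_1$, and $N(n)\ge M^{1/3}$.

\begin{lemma}\label{subconvex}
If $\eta$ is small enough, then $\|\widehat{\uu}_\Xi\|_1^2\la(ZZ_1)^{O(1)}YM^{-1/200}$ for generic rows.
\end{lemma}
\begin{proof}
We suppress factors $(ZZ_1)^{O(1)}$, so that $N(q)\ll Y$. Let $h$ be the product of the primes that divide $n$ exactly once and do not divide $3vdbl$. Then $N(h)\ge M^{1/4}$. Also $F=U_h\phi$, where $\phi$ is, up to a unimodular constant, the form constructed with $n/h$ in place of $n$. Its level is coprime to $h$, and it is bounded together with its derivatives.

Let $k\equiv1\pmod9$ be coprime to $q$, and let $k_2$ be its largest cubefree divisor. The operators $U_h$ and $|D_k$ commute. By Lemma \ref{orth}(2) and \eqref{mixing},
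\begin{align}
\int\langle\Xi|D_k,\Xi\rangle&=\int\langle\phi|D_k,\phi\rangle\cdot\int\ov{(E|D_k)}E+O(N(h)^{-25/64+\varepsilon})\notag\\
&\la N(k_2)^{-1/2}N(k)^{-25/64}+M^{-25/256}.\label{product}
\end{align}
In the second line we used Lemma \ref{orth}(1) for the first integral and \eqref{mixing} for the second. The same bound holds for each term in the Leibniz expansion of a derivative of $\Xi$.

Put $R=M^{1/100}$, and let $\varpi$ run over the $\gg R/\log R$ primes with $\varpi\equiv1\pmod9$, $R<N(\varpi)\le2R$ and $\varpi\nmid q$. The terms $i=1,2$ of \eqref{hecke} contribute nothing to the constant term. Thus $\T_\varpi$ multiplies $\widehat{\uu}_\Xi(\tau)$ by
\[
N(\varpi)^{3i\tau/2}+\psi_0(\varpi)^3N(\varpi)^{-3i\tau/2}.
\]
The scalar matrices in the square of \eqref{hecke} have total coefficient $c_\varpi=\psi_0(\varpi)^3(1+N(\varpi)^{-1})$. We now use the device of \cite{DFI}. At any $\tau_0$, one of $\T_\varpi$ and $\T_\varpi^2-c_\varpi$ has a multiplier of modulus at least $1/2$. Let $\mathcal B_\varpi$ be that operator, rotated so that its multiplier at $\tau_0$ is positive, and let $\mathcal A$ be the mean of the $\mathcal B_\varpi$. The multiplier of $\mathcal A$ has modulus at least $1/4$ on an interval $I$ of length $\asymp1/\log R$ about $\tau_0$. Lemma \ref{horo} gives
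\begin{equation}\label{local}
\int_I(1+\tau^2)^2|\widehat{\uu}_\Xi(\tau)|^2d\tau\la Y\mathcal S(\mathcal A\Xi)^2.
\end{equation}

Expand $\int\langle\mathcal B_\varpi\Xi,\mathcal B_{\varpi'}\Xi\rangle$ into terms $\int\langle\Xi|g,\Xi\rangle$. Each $g$ is proportional to an element of $\Gamma_9(q)D_k\Gamma_9(q)$ for some $k$, and the term then has the same modulus as the left side of \eqref{product}. The absolute values of the coefficients in \eqref{hecke} are those of the ordinary normalised Hecke correspondence. So, by the ordinary Hecke relations, the terms with a given $k$ have total weight $O(N(k)^{1/2})$.

If $\varpi\ne\varpi'$, then $k=\varpi^j\varpi'^{j'}$ with $2\le j,j'\le6$, and \eqref{product} gives $\la R^{84/64-2}+R^6M^{-25/256}$. If $\varpi=\varpi'$, then $k=\varpi^j$ with $j\le12$ even, and we get $\la R^{84/64-1}$. The operator $\mathcal A$ commutes with right derivatives, so $\mathcal S(\mathcal A\Xi)^2\la R^{-11/16}\le M^{-1/200}$. Cover the line by intervals $I$ and apply Cauchy--Schwarz and \eqref{local} on each.
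\end{proof}

\subsection{Conclusion}
There are $\la ZY$ rows in $\E_Z$, of which $\la Z(YZ_1^{-1/2}+M^{1/3}Z_1)$ are not generic. By \eqref{convex} and Lemma \ref{subconvex}, there is an absolute $C$ such that
\[
\E_Z(\alpha^\flat_{y_0},Y)\la Z^{4/3}\E_Z(\alpha^\flat_{y_1},Y)+Z^CMY\big(YZ_1^{-1/2}+M^{1/3}Z_1+Z_1^CYM^{-1/200}\big).
\]
Take $Z_1=Z^{2C+6}$ and then $\eta$ small. For $Y\le ZM^{1/2}$, the last term is $\ll Z^{-2}M^{3/2}Y\le Z^{-5/3}M^{5/3}Y^{2/3}$. With \eqref{smaller} this proves \eqref{goal}, and hence Proposition \ref{two}.\qed

\section{Type-II estimates with a short factor}

\begin{lemma}\label{dual}
Let $\alpha\la1$ be supported on squarefree primary $a$ with $N(a)\ll A$. Then
\[
\sum_{N(k)\le B}\Big|\sum_a\alpha(a)\ov{\chi_a}(k)\rho(ak)\Big|^2\la BA^{13/7}+A^{O(1)}B^{1/2}.
\]
\end{lemma}
\begin{proof}
It is enough to treat $N(k)\asymp B$. Let $F_a=U_a\ff\otimes\ov{\chi_a}$. Choose $y\asymp B^{-1/2}$ so that $\K(|k|y)\gg1$ in this range. By Parseval, the sum is $\ll B$ times the constant term of $|\sum_a\alpha(a)F_a|^2$ at height $y$. The second part of Lemma \ref{horo}, applied to each pair, bounds it by
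\[
\la B\sum_{a_1,a_2}\Big|\int\langle F_{a_1},F_{a_2}\rangle\Big|+A^{O(1)}B^{1/2}.
\]
Each integral is $O(1)$ by Lemma \ref{twist}. Comparing coefficients shows that, up to a unimodular constant,
\[
F_a=N(a)^{-1}\sum_{j\in9\OO/9a^2\OO}\chi_a(j)\,\ff\big|\mat aj0{a^2}.
\]
Let $e=(a_1,a_2)$. The quotient of a matrix occurring in $F_{a_1}$ by one occurring in $F_{a_2}$ is proportional to an element of $\Gamma D_n\Gamma$, where $n$ is primary and $\varpi^3\|n$ for every $\varpi\mid a_1a_2/e^2$. By \eqref{decay} and \eqref{eigen}, the integral is $\la N(e)^2N(a_1a_2/e^2)^{-1/4}$. Use this bound when $N(e)\le A^{1/7}$, and the bound $O(1)$ otherwise. Both ranges contribute $\la A^{13/7}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{short}]
We estimate $\E((\alpha\circledast\beta)^*,H)$ for $H\ge1$. The rows with $N(r)>R$ contribute $\la HM^2/R$. There are $\la HR$ other rows. In each of them, distribute $re_1e_2$ between the two variables, fix their classes modulo $9$, and extract from the short variable its common factor $a_0$ with $nr$. By \eqref{gauss}, we are left with $\la1$ sums
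\[
N(e_2)^{1/2}\sum_{N(b)\ll B}\beta'(b)\sum_{N(a)\ll A}\alpha'(a)\ov{\chi_a}(k)\rho(ak),\qquad k=nra_0b,
\]
where $\alpha',\beta'\la1$, $a$ is squarefree, and $N(k)\ll(HR)^2B$. If $C_0$ is large enough, Cauchy--Schwarz and Lemma \ref{dual} bound the square of each by $\la H^3R^2M^2A^{-1/7}$. Taking $R=A^{1/28}$ gives
\[
\E((\alpha\circledast\beta)^*,H)\la H^4M^2A^{-1/28}.
\]
The proposition now follows from Lemma \ref{reflect}.
\end{proof}

\end{document}
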